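\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newtheorem{exa}[prop]{Example}

\newcommand{\B}{\mathbb B}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\p}{\psi}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\re}{\operatorname{Re}}

\numberwithin{equation}{section}

\begin{document}

\title[Monge-Amp\`ere equations on singular spaces]{Moduli of continuity for complex Monge-Amp\`ere equations on singular K\"ahler spaces}
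\author{Claude}
\date{Autonomous unpublished manuscript}

\setcounter{tocdepth}{1}

\begin{abstract}
We show that on every compact normal K\"ahler space of dimension $n$, Monge-Amp\`ere potentials with density in $L(\log L)^p$, $p>n$, have a uniform logarithmic modulus of continuity. When the associated singular metric dominates a K\"ahler form, its completion is therefore homeomorphic to the space. No assumption is made on the singularities or on the curvature.

The expected H\"older continuity fails on a log canonical cubic threefold, even for smooth densities. We prove that the optimal modulus there is $\exp(-c\sqrt{|\log\de|})$.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The K\"ahler-Ricci flow on the varieties of the Minimal Model Program \cite{ST17} has no classical meaning at the singular points, and neither do the canonical metrics that it should produce. Both are described by weak solutions of degenerate complex Monge-Amp\`ere equations. The viscosity theory of Eyssidieux, Guedj and Zeriahi \cite{EGZ15,EGZ16} was designed to handle such solutions as continuous functions, with no estimate on their derivatives. It leaves open how continuous they are.

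On a compact K\"ahler manifold the answer is known. An $L^q$ density, $q>1$, has a H\"older continuous potential \cite{Kol08,DDG14}, and a density in $L(\log L)^p$, $p>n$, has a potential with a logarithmic modulus of continuity \cite{GPTW21,GGZ25}.

On a singular space the potentials are bounded \cite{EGZ09}. Their continuity was obtained in the projective case \cite{DZ10,CGZ13}, at isolated singularities \cite{GGZ23}, and in general by Cho and Choi \cite{CC24}. These arguments give no modulus. H\"older continuity has been expected (see \cite[Section 3.2]{DGZ16}, \cite{CC24,GKSS25}), but the quantitative results in the literature rest on strong geometric hypotheses. Do and Vu \cite{DV23} obtain logarithmic moduli of every order for polarized varieties with isolated singularities which have a resolution with semipositive anticanonical class. Guo, Ko\l odziej, Song and Sturm \cite{GKSS25} use the partial $C^0$ estimate to prove H\"older continuity on smoothable K\"ahler-Einstein varieties.

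In this article we allow arbitrary normal singularities. We consider
\begin{equation}\tag{MA}\label{MA}
(\om+dd^c\f)^n=f\,\om^n,
\end{equation}
where
\begin{itemize}
\item $X$ is a compact connected normal complex space of dimension $n$;
\item $\om$ is a K\"ahler form on $X$;
\item $f\geq0$ satisfies $\int_Xf\om^n=\int_X\om^n$ and $\int_Xf\log^p(e+f)\,\om^n\leq K$, with $p>n$;
\item the unknown $\f$ is a bounded $\om$-plurisubharmonic ($\om$-psh) function.
\end{itemize}
We fix a distance on $X$, of diameter at most $1/2$, which is locally comparable to the Euclidean distance in local embeddings. We set
$$
m_\f(\de):=\sup\{|\f(x)-\f(y)|\,;\ \dist(x,y)\leq\de\}.
$$

The {\it first section} collects the tools we need. In the {\it second section} we prove a Harnack inequality whose constants do not degenerate at the singular set. It leads in the {\it third section} to our main estimate:

\medskip
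\noindent{\bf Theorem A.}
{\em There are $C,\gamma>0$, depending only on $X,\om,p,K$, such that the solution of \eqref{MA} satisfies
$$
m_\f(\de)\leq\frac{C}{|\log\de|^{\gamma}}\qquad\text{for all }0<\de\leq1/2.
$$}

Apart from the value of $\gamma$, this is optimal on every $X$ (Example \ref{exa:log}). The estimate applies to Monge-Amp\`ere flows as well (Corollary \ref{cor:flow}), and it is strong enough to control the Riemannian geometry of the solution:

\medskip
\noindent{\bf Theorem B.}
{\em Assume that $\om_\f:=\om+dd^c\f$ is a smooth K\"ahler metric on a nonempty Zariski open set $X^\circ\subset X_{\rm reg}$ of $X$, with length distance $d_\f$. Then
$$
d_\f(x,y)\leq C\,|\log\dist(x,y)|^{-\gamma/2}\qquad\text{for all }x,y\in X^\circ.
$$
The identity of $X^\circ$ thus extends to a continuous map from $X$ onto the metric completion of $(X^\circ,d_\f)$. It is a homeomorphism if $\om_\f\geq c\,\om$ for some $c>0$.}
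\medskip

Guo, Song and Sturm identified the completion with $X$ when $\f$ is assumed to be H\"older continuous \cite{GSS26a}, and on log terminal spaces under a lower bound for the Ricci curvature \cite{GSS26b}.

H\"older continuity cannot be counted on in general. Consider the cubic threefold
$$
X_3:=\{x_1^3+x_2^3+x_3^3=0\}\subset\PP^4
$$
with the Fubini-Study form. It is normal and smoothable, with Gorenstein log canonical singularities along a line. In the {\it fourth section} we build barriers around holomorphic discs which come very close to this line, and prove:

\medskip
\noindent{\bf Theorem C.}
{\em Let $\nu(\de)$ be any function tending to $+\infty$ as $\de\to0$. There is $f\in C^\infty(\PP^4)$, positive except at one point, for which the solution of \eqref{MA} on $X_3$ satisfies
$$
m_\f(\de)\geq\exp\big(-\nu(\de)\sqrt{|\log\de|}\big)\qquad\text{for all small }\de .
$$
In particular, a smooth density need not have a H\"older continuous potential.}
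\medskip

The {\it fifth section} shows that this rate is the right one:

\medskip
\noindent{\bf Theorem D.}
{\em If $X=X_3$ and $f\in L^q(\om^3)$ with $q>1$, then
$$
m_\f(\de)\leq C\exp\big(-c\sqrt{|\log\de|}\big),
$$
where $C,c>0$ depend only on $q$ and $\|f\|_{L^q}$.}
\medskip

For $L^q$ densities, the best modulus valid on all normal spaces therefore lies between those of Theorems A and D. We have not determined it. The singularities of $X_3$ are neither isolated nor log terminal, and Theorem C says nothing about these two cases.

\section{Pluripotential tools on K\"ahler spaces}

\subsection{The setting}
A K\"ahler form on $X$ is locally $dd^c\rho$, where $\rho$ is the restriction of a smooth strictly psh function under a local embedding. We fix a resolution $\pi:Y\to X$ by a compact K\"ahler manifold, which is an isomorphism over $X_{\rm reg}$ and whose exceptional set is a normal crossing divisor. Its fibres are connected, since $X$ is normal. Pulling back identifies $\om$-psh functions with $\pi^*\om$-psh functions. For bounded such functions we write $\MA(\f)=(\om+dd^c\f)^n$, and we use the following facts \cite{EGZ09,BEGZ10,GZ17}.
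\begin{itemize}
\item Comparison principle: $\int_{\{\f<\p\}}\MA(\p)\leq\int_{\{\f<\p\}}\MA(\f)$.
\item Domination principle: if $\MA(\f)(\{\f<\p\})=0$, then $\p\leq\f$.
\item Set $\Vol(E)=\int_E\om^n$ and $\Capa(E)=\sup\MA(v)(E)$, the supremum being over $\om$-psh functions $-1\leq v\leq0$. Then
$$
\Vol(E)\leq C\exp\big(-c\Capa(E)^{-1/n}\big).
$$
\item A measure of mass $\Vol(X)$ which is dominated by $A\Capa^{1+\alpha}$, $\alpha>0$, equals $\MA(\f)$ for a bounded $\om$-psh function $\f$. This function is unique up to a constant, and its oscillation is bounded in terms of $A$ and $\alpha$.
\end{itemize}

Let $\mu=f\om^n$ be as in \eqref{MA}. Splitting a set $E$ of small volume along $\{f\leq\Vol(E)^{-1/2}\}$, we get
\begin{equation}\label{eq:mu}
\mu(E)\leq C|\log\Vol(E)|^{-p},\qquad\text{hence}\qquad\mu\leq C\Capa^{p/n}.
\end{equation}
So \eqref{MA} has a solution $\f$, whose oscillation is bounded in terms of $X,\om,p,K$. The letters $C$ and $c$ denote positive constants, large and small respectively, which may change from line to line.

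\subsection{Stability}
The next lemma is Ko\l odziej's stability estimate \cite{Kol98}, in the form given in \cite{EGZ09}. We recall the argument in order to track the rate.

\begin{lem}\label{lem:stab}
There are $C,\gamma_1>0$, depending only on $X,\om,p,K$, with the following property. If $\p\leq\sup\f+1$ is $\om$-psh and $\int_X(\p-\f)_+\,\om^n\leq\eta\leq1/2$, then
$$
\sup_X(\p-\f)\leq C|\log\eta|^{-\gamma_1}.
$$
If $f\in L^q$ with $q>1$, the bound becomes $C\eta^{\gamma_1}$, with constants depending on $q$ and $\|f\|_{L^q}$.
\end{lem}

\begin{proof}
We may assume that $\eta$ is small. Replace $\p$ by $\max(\p,\f)$ and add the same constant to both functions, so that $-M\leq\p\leq0$. Set $k(s)=\Capa(\{\p-\f>s\})^{1/n}$ and $\alpha=p/n-1$. If $-1\leq v\leq0$ is $\om$-psh and $0\leq t\leq1$, then
$$
\{\f<\p-s-(M+1)t\}\subset\{\f<(1-t)\p+tv-tM-s\}\subset\{\f<\p-s\}.
$$
The comparison principle and \eqref{eq:mu} give
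\begin{equation}\label{eq:DG}
t\,k(s+(M+1)t)\leq\mu(\{\p-\f>s\})^{1/n}\leq A\,k(s)^{1+\alpha}.
\end{equation}
If $k(s_0)$ is small, we apply this successively with $t=2A(2^{-j}k(s_0))^\alpha$, $j\geq0$. The bound on $k$ is halved at each step, so $\sup(\p-\f)\leq s_0+Ck(s_0)^\alpha$.

Take $s_0=(M+2)\e$. Since $\Vol(\{\p-\f>\e\})\leq\eta/\e$, the first inequality in \eqref{eq:DG} yields $k(s_0)\leq C\e^{-1}|\log(\eta/\e)|^{-p/n}$, and we choose $\e=|\log\eta|^{-1/2}$. When $f\in L^q$ we have $k(s_0)\leq C\e^{-1}(\eta/\e)^{(q-1)/nq}$, and we take for $\e$ a small power of $\eta$.
\end{proof}

The \L ojasiewicz inequality for the analytic subset $Y\times_XY$ of $Y\times Y$ provides $a\in\,]0,1]$ with the following property. For all $x,y\in Y$ there are $x',y'$ in the same fibre of $\pi$ such that
\begin{equation}\label{eq:loj}
\dist_Y(x,x')+\dist_Y(y,y')\leq C\dist(\pi(x),\pi(y))^a.
\end{equation}
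In particular, two points of $X$ at distance $\de$ are joined by a path of diameter at most $C\de^a$. We set
$$
\f^\de(x):=\sup_{B(x,\de)}\f .
$$

\begin{lem}\label{lem:L1}
One has $\int_X(\f^\de-\f)\,\om^n\leq C\de^{a/2}$.
\end{lem}

\begin{proof}
Put $t=C\de^a$. The $t$-neighbourhood of the exceptional divisor has volume $O(t^2)$. If $x\in Y$ lies outside it, then $\pi^{-1}B(\pi(x),\de)\subset B_Y(x,t)$ by \eqref{eq:loj}. It thus suffices to consider a bounded psh function $u\leq0$ in a chart of $Y$. Let $\bar u(z)$ be its mean value on $B(z,\sqrt t)$. The submean inequality on balls of radius $\sqrt t+t$ gives $\sup_{B(z,t)}u\leq\bar u(z)+C\sqrt t$. By Jensen's formula, the local $L^1$ norm of $\bar u-u$ is $O(t)$.
\end{proof}

\subsection{Finite projections}\label{sec:proj}
Every point of $X$ has a neighbourhood $U$ which is a closed analytic subset of a product of balls $B\times B'\subset\C^n\times\C^m$, and for which the projection $\pr:U\to B$ is a branched covering, of degree $d$ say. We take $B'$ of diameter at most $1$. We write $x=(z,w)$, and we let $w_1(z),\dots,w_d(z)\in B'$ be the fibre over $z$, counted with multiplicities.

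For a linear form $\lambda$ of norm one, the polynomial $\prod_i(T-\lambda(w_i(z)))$ has bounded holomorphic coefficients. After shrinking $B$, any $(z',w')\in U$ therefore satisfies $\prod_i|\lambda(w'-w_i(z))|\leq C|z-z'|$. We can choose $\lambda$ so that $|\lambda(w'-w_i(z))|\geq c|w'-w_i(z)|$ for all $i$, and we get
\begin{equation}\label{eq:roots}
\min_i|w'-w_i(z)|\leq C|z-z'|^{1/d}.
\end{equation}
Consequently, a connected subset of $U$ whose projection has diameter $t$ has diameter at most $Ct^{1/d}$.

If $V\subset B$ is a domain, each component of $\pr^{-1}(V)$ is a branched covering of $V$. If $u$ is psh on a union of such components, its maximum along the fibres is psh on $V$.

\section{A Harnack inequality across the singularities}

The following proposition is the key use of normality. In $\C^n$ it is the three circles theorem. For a fixed singular centre it is a relative of Izumi's inequality \cite{Izu85}. What matters here is that it is uniform in the centre.

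\begin{prop}\label{prop:harnack}
There is $b>1$, depending only on $X$, with the following property. For every $\La\geq b$ there are $\theta,\de_0>0$ such that
$$
\inf_{B(x,\de^b)}v\geq\theta\inf_{B(x,\de^\La)}v
$$
for all $x\in X$, all $\de\leq\de_0$ and all bounded plurisuperharmonic functions $v\geq0$ on $B(x,\de)$.
\end{prop}

In this section and the next one we write $L=|\log\de|$.

\subsection{Coverings of a punctured disc}
We start in dimension one, where we use Moser's estimate for the logarithm of a supersolution \cite{Mos61}.

\begin{lem}\label{lem:curve}
Let $\La\geq2$ and $\de\leq1/10$. Let $A\subset D(0,\de^2)$ have at most $N$ elements, let $z_0\in D(0,\de^2)\setminus A$, and assume that the points of $A\cup\{z_0\}$ are at mutual distances at least $\de^\La$. Let $\Gamma$ be a connected unramified covering of $D(0,1)\setminus A$ of degree at most $d$, and let $v\geq0$ be a bounded superharmonic function on $\Gamma$.

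If $v\geq1$ on one sheet above $D(z_0,\de^\La)$, then $v\geq\theta$ at every point above $z_0$, where $\theta>0$ depends only on $d,N,\La$.
\end{lem}

\begin{proof}
The function $v$ extends superharmonically across the punctures. Put $u=\log(v+t)$ with $t>0$. Then $\Delta u\leq-|\nabla u|^2$, so $\int\chi^2|\nabla u|^2\leq4\int|\nabla\chi|^2$ for every cut-off function $\chi$. Take $\chi$ equal to $1$ for $|z|\leq\de$, to $0$ for $|z|\geq\sqrt\de$, and affine in $\log|z|$ in between. We obtain
\begin{equation}\label{eq:moser}
\int_{\Gamma\cap\{|z|<\de\}}|\nabla u|^2\leq C/L .
\end{equation}

Set $\Omega=\overline D(0,\de/2)\setminus\bigcup_{\zeta\in A}D(\zeta,\de^\La/10)$ and
$$
r(z)=\max\{\dist(z,A\cup\{z_0\}),\ \de^\La/10\}.
$$
The function $r$ is $1$-Lipschitz and $\int_{D(0,\de)}r^{-2}\leq CL$. We can therefore cover $\Omega$ by at most $CL$ discs $D_i=D(z_i,r(z_i)/20)$ with $z_i\in\Omega$, the first one centred at $z_0$, so that the discs $10D_i$ have bounded overlap. The latter lie in $D(0,\de)\setminus A$, and $D_j\subset10D_i$ whenever $D_j$ meets $D_i$.

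Since $\Omega$ is a deformation retract of $D(0,1)\setminus A$, its preimage in $\Gamma$ is connected. Any two lifts of $D_0$ are thus joined by a chain of at most $CL$ distinct lifts $\tilde D_i$, each meeting the next. By the Poincar\'e inequality, the Cauchy-Schwarz inequality and \eqref{eq:moser}, the mean values of $u$ on the two ends differ by at most
$$
C\sum_i\Big(\int_{10\tilde D_i}|\nabla u|^2\Big)^{1/2}\leq C\sqrt L\,\sqrt{C/L}\leq C .
$$
On one lift of $D_0$ we have $u\geq0$. As $u$ is superharmonic, $u\geq-C$ at the centre of every lift. It remains to let $t\to0$.
\end{proof}

\subsection{Slicing by curves}

\begin{proof}[Proof of Proposition \ref{prop:harnack}]
By compactness, and since $b$ may be increased, it is enough to treat the points $x$ in a small neighbourhood of a given point. We use a projection as in \S\ref{sec:proj}. We choose coordinates $z=(z_1,z')$ in which it is unramified outside $\{P=0\}$, where $P$ is a Weierstrass polynomial in $z_1$ of degree $N\geq1$ whose discriminant $\Delta(z')$ is not identically zero. Write $\pr(x)=\zeta=(\zeta_1,\zeta')$. Throughout, $\de$ is small.

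\smallskip
{\bf Step 1.} {\it Choice of a neighbourhood.}
One of the $N+1$ disjoint annuli
$$
\de^{m+3}\leq|z_1-\zeta_1|\leq\de^{m-1},\qquad m=2d,\ 2d+5,\ \dots,\ 2d+5N,
$$
contains no root of $P(\cdot,\zeta')$. Fix this $m$ and put $b_1=N(2d+5N+4)$. When $|z'-\zeta'|<\de^{b_1}$ the roots move by $O(\de^{m+4})$, so $P(\cdot,z')$ has no root in $\{\de^{m+2}\leq|z_1-\zeta_1|\leq\de^m\}$.

Let $V=D(\zeta_1,\de^m)\times B(\zeta',\de^{b_1})$, and let $W$ be the component of $\pr^{-1}(V)$ which contains $x$. Set $b=(b_1+1)/a$. The consequences of \eqref{eq:loj} and \eqref{eq:roots} noted above give
$$
B(x,\de^b)\subset W\subset B(x,\de).
$$

{\bf Step 2.} {\it The slices are connected.}
For $z'\in B(\zeta',\de^{b_1})$ with $\Delta(z')\neq0$, let $\Gamma_{z'}$ be the part of $W\setminus\{P=0\}$ lying above $z'$. We check that it is connected by the classical Zariski-van Kampen argument.

Fix $z_1^\circ$ with $|z_1^\circ-\zeta_1|=\de^{m+1}$. The covering $W\to V$ is trivial above $\{z_1^\circ\}\times B(\zeta',\de^{b_1})$, and the components of $\Gamma_{z'}$ define a partition of its sheets there. The family $(\Gamma_{z'})$ is locally topologically trivial over the connected set $\{\Delta\neq0\}$, so this partition does not depend on $z'$. Each block then defines an open and closed subset of $W\setminus\{P\Delta=0\}$. This set is connected, because $W$ is connected and normal. Hence there is only one block.

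\smallskip
{\bf Step 3.} {\it Conclusion.}
Assume $v\geq1$ on $B(x,\de^\La)$, and put $\La_1=d(\La+1)$. The component of $\pr^{-1}B(\zeta,2\de^{\La_1})$ through $x$ lies in $B(x,\de^\La)$, so $v\geq1$ on it.

Let $k\geq1$ bound the vanishing order of $P\Delta$. By the Cauchy estimates there is $z^*$ with $|z^*-\zeta|\leq\de^{\La_1}$ and $|P\Delta(z^*)|\geq c\de^{k\La_1}$. Put $\La_2=k\La_1+1$. Such a lower bound persists at every $z\in B(z^*,\de^{\La_2})$, so $z_1$ and the roots of $P(\cdot,z')$ are at mutual distances at least $\de^{\La_2}$. Moreover $v\geq1$ on one sheet of $\Gamma_{z'}$ above $D(z_1,\de^{\La_2})$.

Lemma \ref{lem:curve} now applies to $\Gamma_{z'}$, after a dilation of ratio $\de^{-m}$. It shows that the plurisuperharmonic function
$$
\underline v(z):=\min\{v(y)\,;\ y\in W,\ \pr(y)=z\}
$$
is at least some $\theta_1>0$ on $B(z^*,\de^{\La_2})$. It is nonnegative on $B(z^*,\de^{b_1}/2)\subset V$. The three circles theorem on the lines through $z^*$ gives $\underline v\geq\theta_1/(2\La_2)$ on $B(z^*,C\de^{b_1+1})$. This ball contains $\pr(B(x,\de^b))$.
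\end{proof}

\section{The logarithmic modulus of continuity}

\subsection{Improving the oscillation}
We normalize the solution of \eqref{MA} by $1\leq\f\leq M$. We measure its oscillation at scale $\de$ by the condition
\begin{equation}\label{eq:H}
(1-\e)\f^\de\leq\f\quad\text{on }X .
\end{equation}
The factor $1-\e$ leaves room for cut-off functions, as in the continuity proofs of \cite{Kol98,DZ10,CC24}. The use of finite projections, with an induction over strata, is inspired by \cite{FN80}. We do not assume that $\f$ is continuous.

\begin{prop}\label{prop:gain}
There are $c,\de_0>0$, depending only on $X,\om,p,K$, with the following property. If \eqref{eq:H} holds with $\de\leq\de_0$ and $L^{-\gamma_1/2}\leq\e\leq1$, then
$$
(1-\e)\f^{\de^b}\leq\f-c\e\quad\text{on }X.
$$
\end{prop}

\begin{proof}
Set $G(x,t)=\f(x)-(1-\e)\f^t(x)$, which is nonnegative for $t\leq\de$. It is enough to show that $G(x,\de^b)\geq c\e$ on compact subsets of a chart $U$ as in \S\ref{sec:proj}. We may assume that $\om=dd^c\rho$ on $U$, where $\rho$ is $C_1$-Lipschitz.

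\smallskip
{\bf Step 1.} {\it Changing the scale.}
The function
$$
v(y)=\f(x)-(1-\e)\big(\f(y)+\rho(y)-\rho(x)\big)+C_1\de
$$
is plurisuperharmonic. For $t\leq\de$, its infimum on $B(x,t)$ lies between $G(x,t)$ and $G(x,t)+2C_1\de$. For each $\La\geq b$, Proposition \ref{prop:harnack} thus gives
\begin{equation}\label{eq:upgrade}
G(x,\de^b)\geq\theta(\La)\,G(x,\de^\La)-2C_1\de .
\end{equation}

{\bf Step 2.} {\it The induction.}
For $1\leq k\leq d$ and $x=(z,w)\in U$, set
$$
D_k(x)=\max_{|I|=k}\ \prod_{i<j,\ i,j\in I}|w_i(z)-w_j(z)| ,
$$
and put $D_{d+1}=0$. These functions are continuous and at most $1$. We have $D_1=1$, and $\log D_k$ is psh for $k\leq d$. We prove the following statement by descending induction on $k$.

\smallskip
\noindent$(S_k)$ {\it For every compact set $E\subset U$ and every $\La\geq b$ there are $c,\de_0>0$ such that, under the hypotheses of the proposition, $G(x,\de^b)\geq c\e$ at all $x\in E$ with $D_k(x)\geq\de^\La$.}
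\smallskip

The statement $(S_{d+1})$ is empty, and $(S_1)$ is our goal. Assume $(S_{k+1})$ and fix $E$ and $\La$. Choose a smooth function $0\leq\chi\leq1$, equal to $1$ on $E$, with compact support $E'$ in an open set $U'\Subset U$. Put $\La_1=5\La d^2$ and
$$
O=\{x\in U'\,;\ D_k(x)>\de^{3\La},\ D_{k+1}(x)<\de^{\La_1}\}.
$$

{\bf Step 3.} {\it Regularizing within a cluster of sheets.}
Let $x=(z,w)\in O$. Some $k$ of the points $w_i(z)$ are pairwise more than $\de^{3\La}$ apart. Among any $k+1$ of them, two are less than $\de^{5\La}$ apart. Each distance $|w_i(z)-w|$ is therefore either less than $2\de^{5\La}$ or more than $\de^{3\La}/2$. Put $\eta=\de^{5\La d}$. By \eqref{eq:roots}, every $(z',w')\in U$ with $|z'-z|<2\eta$ satisfies
\begin{equation}\label{eq:gap}
|w'-w|\leq C\de^{5\La}\qquad\text{or}\qquad|w'-w|\geq\de^{3\La}/3 .
\end{equation}
Define
$$
N(x)=\{(z',w')\in U\,;\ |z'-z|\leq\eta,\ |w'-w|\leq\de^{4\La}\},\qquad\Phi(x)=\max_{N(x)}(\f+\rho).
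$$
With $\La_2=5\La d+1$ we have $B(x,\de^{\La_2})\subset N(x)\subset B(x,\de^b)$.

We claim that $\Phi$ is psh on $O$. Indeed, the points satisfying the first alternative in \eqref{eq:gap} form a union of components of $\pr^{-1}B(z,2\eta)$. The maximum $u$ of $\f+\rho$ along the fibres of this union is psh on $B(z,2\eta)$. For $y$ close to $x$, \eqref{eq:gap} shows that $\Phi(y)=\max_{|h|\leq\eta}u(\pr(y)+h)$, which is psh.

\smallskip
{\bf Step 4.} {\it Gluing.}
Choose $\kappa\in\,]0,1]$ so that $\kappa\chi$ is $\om$-psh and $\kappa$ is at most the constant $c$ given by $(S_{k+1})$ for $E'$ and $2\La_1$. The function
$$
\p=(1-\e)(\Phi-\rho)-C_1\de+\kappa\e\Big(\chi+\frac{\log D_k}{2\La L}\Big)
$$
is $\om$-psh on $O$, and it satisfies
\begin{equation}\label{eq:psi}
-G(\cdot,\de^{\La_2})-2C_1\de\ \leq\ \p-\f-\kappa\e\Big(\chi+\frac{\log D_k}{2\La L}\Big)\ \leq\ -G(\cdot,\de^b).
\end{equation}
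Since $G\geq0$, we have $\p\leq\f$ outside $E'$ and on $\{D_k\leq\de^{2\La}\}$. By $(S_{k+1})$, we also have $\p\leq\f$ on $E'\cap\{D_{k+1}\geq\de^{2\La_1}\}$. Hence $\{\p>\f\}$ is relatively compact in $O$, and $\max(\p,\f)$ extends by $\f$ to an $\om$-psh function on $X$.

This function is at most $\f^\de$, because $\kappa\leq1\leq\f$. Lemmas \ref{lem:L1} and \ref{lem:stab} then show that
\begin{equation}\label{eq:psi2}
\p\leq\f+CL^{-\gamma_1}\quad\text{on }O.
\end{equation}

Now let $x\in E$ satisfy $D_k(x)\geq\de^\La$. If $x\notin O$, then $D_{k+1}(x)\geq\de^{\La_1}$ and $(S_{k+1})$ applies. If $x\in O$, then \eqref{eq:psi}, \eqref{eq:psi2} and the bound $\e\geq L^{-\gamma_1/2}$ give
$$
G(x,\de^{\La_2})\geq\kappa\e/2-CL^{-\gamma_1}\geq\kappa\e/4
$$
for small $\de$. Together with \eqref{eq:upgrade}, this proves $(S_k)$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Choose $0<\gamma\leq\gamma_1/2$ with $b^{-\gamma}\geq1-c/M$. Since $1\leq\f\leq M$, the conclusion of Proposition \ref{prop:gain} implies \eqref{eq:H} for the pair $(\de^b,b^{-\gamma}\e)$.

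We may assume $\de_0\leq1/e$. Set $\de_j=\de_0^{b^j}$ and $\e_j=b^{-\gamma j}$, so that $\e_j\geq|\log\de_j|^{-\gamma_1/2}$. Condition \eqref{eq:H} is trivial for $(\de_0,\e_0)$, hence it holds for every $(\de_j,\e_j)$. Thus $\f^{\de_j}-\f\leq M\e_j=C|\log\de_j|^{-\gamma}$, and the theorem follows.
\end{proof}

\begin{exa}\label{exa:log}
As in \cite{GPTW21}, take coordinates $z$ centred at a smooth point, a cut-off function $\chi$ and a small $c>0$. The function $c\chi(z)(-\log|z|)^{-\gamma}$ is $\om$-psh, and its density near $0$ is comparable to $|z|^{-2n}(-\log|z|)^{-n(\gamma+1)-1}$. This belongs to $L(\log L)^p$ as soon as $\gamma>p/n-1$.
\end{exa}

\subsection{Monge-Amp\`ere flows}
The constants above involve $\om$ only through a two-sided comparison with a fixed K\"ahler form and a Lipschitz bound for its local potentials. They are thus uniform along a path $(\om_t)_{0<t<T}$ which stays, locally in $t$, in the convex hull of finitely many K\"ahler forms. For such a path, consider the flow
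\begin{equation}\label{eq:flow}
(\om_t+dd^c\f_t)^n=e^{\partial_t\f+F(t,x,\f)}f\om^n ,
\end{equation}
with $F$ continuous and $f$ as in \eqref{MA}. As in \cite{GLZ20}, a weak solution is a family of bounded $\om_t$-psh functions, locally Lipschitz in $t$ uniformly in $x$, which satisfies \eqref{eq:flow} for almost every $t$.

\begin{coro}\label{cor:flow}
Let $\f$ be a weak solution of \eqref{eq:flow} on a compact normal K\"ahler space, and let $J\subset\,]0,T[$ be a compact interval. There are $C,\gamma>0$ such that, for $s,t\in J$ and $x,y\in X$,
$$
|\f_t(x)-\f_s(y)|\leq C|t-s|+C|\log\dist(x,y)|^{-\gamma}.
$$
\end{coro}

\begin{proof}
The exponential factor is bounded for $t$ near $J$. Theorem A therefore applies to almost every $\f_t$, with uniform constants. The Lipschitz bound in time gives the rest.
\end{proof}

\subsection{Metric completions}
On manifolds, distance bounds are deduced from moduli of continuity in \cite{Li21,GPTW21,GGZ25,Vu23}. We follow this approach on $Y$, summing over the scales $t,t^2,t^4,\dots$, and then descend to $X$.

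\begin{proof}[Proof of Theorem B]
Fix $x_0\in X^\circ$ and set $u=d_\f(x_0,\pi(\cdot))$ on $Y^\circ=\pi^{-1}(X^\circ)$. In a chart of $Y$ write $\pi^*\om_\f=dd^c\Phi$, with $\Phi=(\rho+\f)\circ\pi$. A holomorphic disc which meets $Y^\circ$ lies in $Y^\circ$ except for a discrete set, and $|\nabla u|^2\leq C\Delta\Phi$ almost everywhere on it. Points being removable, the restriction of $u$ to the disc belongs to $W^{1,2}_{\rm loc}$.

Let $x,y\in Y^\circ$ be close to each other, and work on the complex line through them. Jensen's formula between the radii $t$ and $\sqrt t$, together with Theorem A, gives
\begin{equation}\label{eq:energy}
\int_{D(x,t)}|\nabla u|^2\leq C\int_{D(x,t)}\Delta\Phi\leq C|\log t|^{-1-\gamma}.
\end{equation}
By the Cauchy-Schwarz inequality, the means of $u$ on the circles of radii $t$ and $t^2$ about $x$ differ by at most $C|\log t|^{-\gamma/2}$. Summing a geometric series, we find that $u(x)$ is within $C|\log t|^{-\gamma/2}$ of the mean of $u$ on $D(x,t)$. The same holds at $y$. For $t=|x-y|$ we compare the two means by the Poincar\'e inequality on $D(x,2t)$ and \eqref{eq:energy}. Hence $u$ extends to $Y$, with modulus of continuity $C|\log t|^{-\gamma/2}$.

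Next, $u$ is constant on the fibres of $\pi$. Indeed, a small disc contained in a fibre is a limit of translated discs which meet $Y^\circ$. On these discs $\Phi$ converges uniformly to a constant, so the local Dirichlet integrals of $u$ tend to $0$. Thus $u$ is constant on the original disc, and then on the whole fibre, by continuity and connectedness.

The distance estimate now follows from \eqref{eq:loj}. The resulting map from $X$ to the completion has compact dense image, so it is onto. If $\om_\f\geq c\,\om$, then $d_\f\geq c'\dist$ and the map is also injective.
\end{proof}

\section{Existence of non-H\"older solutions}

From now on $X=X_3$, and $\dist$ is the Fubini-Study distance. Let $S\subset\C^3$ be the cone $\{x_1^3+x_2^3+x_3^3=0\}$. We work in the affine chart $X_0=S\times\C$, with points $\xi=(x,\zeta)$. There $\om=dd^c\tau$ with $\tau=\frac12\log(1+|\xi|^2)$.

The Fermat cubic curve is isomorphic to some $\C/\mathbb L$. By the Appell-Humbert theorem we can scale $\mathbb L$ so that the isomorphism is given by theta functions $\vartheta:\C\to\C^3\setminus\{0\}$ with
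$$
\vartheta(z+\lambda)=\alpha(\lambda)e^{2\bar\lambda z+|\lambda|^2}\vartheta(z),\qquad|\alpha(\lambda)|=1,\quad\lambda\in\mathbb L.
$$
The map $\Psi(z,v)=e^v\vartheta(z)$ is a covering of $S\setminus\{0\}$ by $\C^2$, and
$$
r(\Psi(z,v)):=e^{\re v+|z|^2},\qquad r(0):=0,
$$
is well defined on $S$. We normalize $\vartheta$ so that $c_0r(x)\leq|x|\leq r(x)$. Note that
\begin{equation}\label{eq:theta}
\Psi(z+\lambda+y,\,v+v')=\alpha(\lambda)e^{v+2\bar\lambda z+|\lambda|^2}\ \Psi(z+y,\,v'+2\bar\lambda y).
\end{equation}

\begin{lem}\label{lem:chart}
There is $c_1>0$ with the following property. Let $P=(z,v)$, $x=\Psi(P)$ and $t=c_1/(1+|z|)$. Then $Q\mapsto\Psi(P+Q)$ maps $\{|Q|<t\}$ biholomorphically onto an open subset of $S$ which contains $\{x'\in S\,;\ |x'-x|<t^2r(x)\}$, and
$$
t|Q|\leq|\Psi(P+Q)-x|/r(x)\leq|Q|/t .
$$
\end{lem}

\begin{proof}
For $v=0$ and $z$ in a compact fundamental domain, this is the inverse function theorem. The general case follows from \eqref{eq:theta}. Indeed $S$ is a cone, and the linear map $(y,v')\mapsto(y,v'+2\bar\lambda y)$ and its inverse have norm $O(1+|\lambda|)$.
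\end{proof}

\subsection{Discs close to the singular line}
The mechanism of the example is contained in the next proposition. A psh function whose constants are of size $e^{O(\ell)}$ vanishes near the boundary of a disc, hence at its centre, and yet is at least $1$ at distance $e^{-c\ell^2}$ from that centre.

\begin{prop}\label{prop:well}
For every large integer $\ell$ there are a holomorphic map $F:\C\to S\setminus\{0\}$ and a continuous psh function $U\geq0$ on $X_0$ such that:
\begin{enumerate}[(i)]
\item $|F|\leq1$ on the closed unit disc, $|F|\geq c_0$ on its boundary, and $|F(0)|\leq e^{-\ell^2/1600}$;
\item $U=0$ on the $e^{-4\ell}$-neighbourhood of $\Sigma=\{(F(\zeta),\zeta)\,;\ |\zeta|=1\}$;
\item $U(0,0)\geq1$ and $U(\xi)\leq e^{3\ell}(1+\log^+|\xi|)$.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf Step 1.} {\it The disc.}
We use a lacunary polynomial, the standard example of a Bloch function with large $L^2$ norm. Set
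$$
h(\zeta)=\frac{\sqrt\ell}{40}\sum_{j=1}^\ell\zeta^{2^j},\qquad k(\zeta)=\frac{\ell}{1600}\Big(\ell+2\sum_{1\leq j<i\leq\ell}\zeta^{2^i-2^j}\Big),
$$
and $F=\Psi(h,-k)$. The function $s:=-\log r(F)=\re k-|h|^2$ is superharmonic, it vanishes on the unit circle, and $s(0)=\ell^2/1600$. This proves (i).

Put $R=1+2^{-\ell}$ and $R_1=1+4^{-\ell}$. For $|\zeta|\leq R$ we have $|h|\leq\ell^{3/2}$ and $|\nabla s|\leq C\ell^32^\ell$. Therefore
\begin{equation}\label{eq:s}
|s|\leq1\ \text{ if }\ \big||\zeta|-1\big|\leq4^{-\ell},\qquad\text{and}\qquad|F|\leq e\ \text{ if }\ |\zeta|\leq R_1.
\end{equation}
For $t=|\zeta|/R<1$ we have $\sum_j2^jt^{2^j-1}\leq2/(1-t)$ and $R^{2^\ell}\leq e$. Hence $|h'|\leq\frac{e\sqrt\ell}{10}(1-t^2)^{-1}$. The function $H=-\log(1-t^2)$ satisfies $H_{\zeta\bar\zeta}=R^{-2}(1-t^2)^{-2}\geq8|h'|^2/\ell$, so
\begin{equation}\label{eq:bloch}
H+8s/\ell\quad\text{is subharmonic on }\{|\zeta|<R\}.
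\end{equation}

{\bf Step 2.} {\it Two psh functions.}
On $S\times\{|\zeta|<R\}$ set
$$
T=\frac1\ell\big(\log|x-F(\zeta)|+s(\zeta)\big),\qquad u_2=\exp(H+8T+2).
$$
By \eqref{eq:bloch}, $u_2$ is psh.

On the tube $\{T<-1/8\}$, Lemma \ref{lem:chart} provides a holomorphic map $Q$, with values in $\C^2$, such that $x=\Psi((h,-k)(\zeta)+Q(x,\zeta))$. The function $T'=\ell^{-1}\log|Q|$ is psh, and it differs from $T$ by at most $2\ell^{-1}\log\ell$. The map $(a_1,a_2)\mapsto(a_1)_+^2/(1-a_2)$ is convex and nondecreasing in each variable on $\{a_2<1\}$. Consequently
$$
u_1=e^H(1+T')_+^2=\frac{(1+T')_+^2}{1-|\zeta|^2/R^2}
$$
is psh on the tube.

Since $1/4>e^{-2}$ and $9/16<1$, for large $\ell$ we have $u_1>u_2$ on $\{T=-1/2\}$ and $u_1<u_2$ on $\{T=-1/4\}$. The function
$$
u=\begin{cases}u_1&\text{on }\{T\leq-1/2\},\\ \max(u_1,u_2)&\text{on }\{-1/2\leq T\leq-1/4\},\\ u_2&\text{on }\{T\geq-1/4\}\end{cases}
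$$
is thus continuous and psh on $S\times\{|\zeta|<R\}$. It vanishes on $\{T\leq-2\}$. As $T(0,0)\geq\ell^{-1}\log c_0$, we have $u(0,0)\geq1$.

\smallskip
{\bf Step 3.} {\it Extension.}
Let $\Pi=\{|x|\leq4,\ |\zeta|\leq R_1\}$. By \eqref{eq:s} we have $u\leq Ce^H\leq C2^\ell$ on $\Pi\cap\{|\zeta|=R_1\}$. The bound $u\leq C2^\ell$ extends to $\Pi$ by the maximum principle in $\zeta$. The function
$$
u_3=10^\ell\max\big\{\log(|x|/2),\ \log(|\zeta|/\sqrt{R_1})\big\}
$$
is at least $10^\ell4^{-\ell-1}>u$ on $\partial\Pi$. We set $U=\max(u,u_3)$ on $\Pi$ and $U=u_3$ elsewhere. Then (iii) holds.

By \eqref{eq:s} and the Cauchy estimates, $|F'|\leq C4^\ell$ for $|\zeta|\leq\sqrt{R_1}$. On the $e^{-4\ell}$-neighbourhood of $\Sigma$ we thus have $|x-F(\zeta)|\leq C4^\ell e^{-4\ell}$. Hence $T\leq-2$ and $u_3<0$ there, which proves (ii).
\end{proof}

\subsection{Barriers}
We now place copies of these discs at scales tending to the origin. The indices $\ell$ and $m$ run over $\{\ell_0,\ell_0+10,\ell_0+20,\dots\}$, where $\ell_0$ is large. Fix weights $b_\ell>0$ such that
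\begin{equation}\label{eq:b}
\sum b_\ell=1,\qquad2\leq b_\ell/b_{\ell+10}\leq\ell,\qquad b_\ell/b_{\ell+10}\to+\infty.
\end{equation}
They decay faster than any exponential, and $b_\ell\geq c\,e^{-\ell\log\ell}$.

Let $\sigma$ be a regularized maximum of $\log|\zeta|$ and $\log|x|-2$. It is smooth and psh on $\C^4\setminus\{0\}$, it equals $\log|\zeta|$ on $\{|x|\leq|\zeta|\}$, and $\sigma(\lambda\xi)=\sigma(\xi)+\log|\lambda|$. Let $\eta$ be a smooth convex function on $\R$ with $\eta(t)=t_+$ for $|t|\geq1$. Set
$$
\Gamma=\sum_mb_m\,\eta(\sigma+m+5),\qquad L_\ell=\sum_{m\geq\ell}b_m(\sigma+m+5).
$$
Then $\Gamma=L_\ell$ on $\{|\sigma+\ell|\leq4\}$.

The map $A_\ell(x,\zeta)=e^{-\ell}(x,\zeta+3)$ is an automorphism of $X_0$. With $U$ and $\Sigma$ given by Proposition \ref{prop:well} for the index $\ell$, set $U_\ell=U\circ A_\ell^{-1}$ and $\Sigma_\ell=A_\ell(\Sigma)$. Choose a smooth function $0\leq\beta_\ell\leq1$, equal to $1$ on $\Sigma_\ell$ and supported in its $e^{-5\ell}$-neighbourhood, whose derivatives of order $j$ are $O(e^{5j\ell})$. On its support,
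\begin{equation}\label{eq:supp}
U_\ell=0,\qquad0\leq\sigma+\ell\leq2,\qquad c_0|\zeta|/5\leq|x|\leq|\zeta|.
\end{equation}
We define an obstacle $g$ and barriers $u_\ell$ by
$$
g=\Gamma-\sum_mb_m\beta_m,\qquad u_\ell=L_\ell-b_\ell+b_\ell e^{-4\ell}\big(U_\ell-\tfrac12\big)+2\Theta ,
$$
where $\Theta=c_2\int_0^\tau e^{-1/t}dt$ and $c_2>0$ is small.

By \eqref{eq:b}, $g-\tau$ extends to a smooth function on $\PP^4$. Each $u_\ell$ is psh on $X_0$, continuous outside the origin, and tends to $-\infty$ at the origin. Moreover
\begin{equation}\label{eq:Theta}
dd^c\Theta\geq c_2e^{-1/\tau}\om\geq c_2\exp(-2-2|\xi|^{-2})\,\om .
\end{equation}
We put $\varrho=\min(|\xi|,1)$, with the value $1$ at infinity.

\begin{lem}\label{lem:barrier}
If $c_2$ is small enough, there are $c,N>0$ and a function $\La>0$ on $X\setminus\{0\}$, with $\La=O(\varrho^j)$ for every $j$, such that for all large $\ell$:
\begin{enumerate}[(i)]
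\item $g-u_\ell\geq c\,\Gamma\varrho^4\geq c^2\exp(-\varrho^{-2})$ on $X_0\setminus\{0\}$;
\item on each ball $B(\xi,c\varrho(\xi))$,
$$
-\La(\xi)\,\om\leq dd^cg\leq\La(\xi)\,\om\qquad\text{and}\qquad g-u_\ell\geq c\,\La(\xi)\varrho(\xi)^{2N}.
$$
\end{enumerate}
\end{lem}

\begin{proof}
For $\xi$ close to $0$, let $m$ be the least index with $\sigma(\xi)+m+6>0$. Then $m=|\log\varrho|+O(1)$ and $b_{m+10}\leq\Gamma(\xi)\leq Cb_m$. The Hessian of $g$ at $\xi$ is $O(b_m\varrho^{-10})$. In view of \eqref{eq:b}, the following hold near the origin:
\begin{itemize}
\item $\exp(-C\log^2\varrho)\leq\Gamma$, and $\Gamma=O(\varrho^j)$ for every $j$;
\item $\Gamma$ changes at most by a factor $C\varrho(\xi)^{-1}$ on $B(\xi,c\varrho(\xi))$;
\item the Hessian of $g$ is $O(\Gamma\varrho^{-11})$.
\end{itemize}
So (ii) follows from (i), with $\La=C\min(\Gamma,1)\varrho^{-12}$. Since $\Gamma-\tau$ is bounded at infinity, we also have $\Theta\leq Cc_2\Gamma\varrho^4$ everywhere.

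To prove (i), let $\ell>\ell_0$ and $W=\Gamma-L_\ell+b_\ell$. Since $\eta(t)\geq t_+$,
$$
W\geq\sum_{m<\ell}b_m\eta(\sigma+m+5)\qquad\text{and}\qquad W\geq b_\ell\big(1+(|\sigma+\ell|-5)_+\big).
$$
The terms of $\Gamma$ with $m\geq\ell$ add up to at most $Cb_\ell(1+(\sigma+\ell)_+)$, so $W\geq c\Gamma$. Now
$$
g-u_\ell+2\Theta=W-\sum_mb_m\beta_m-b_\ell e^{-4\ell}U_\ell+\tfrac12b_\ell e^{-4\ell}.
$$
On the support of $\beta_\ell$ we have $W=b_\ell$, $U_\ell=0$ and $\varrho\leq Ce^{-\ell}$. The right-hand side is then at least $\frac12b_\ell e^{-4\ell}\geq c\Gamma\varrho^4$.

Elsewhere it is at least $W/2$. Indeed the $\beta_m$ have disjoint supports, and \eqref{eq:supp} together with the two lower bounds for $W$ gives $b_m\beta_m\leq W/4$ for $m\neq\ell$. By Proposition \ref{prop:well}(iii),
$$
b_\ell e^{-4\ell}U_\ell\leq Ce^{-\ell}b_\ell\big(1+(\sigma+\ell)_+\big)\leq W/4 .
$$
Taking $c_2$ small absorbs the term $2\Theta$.
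\end{proof}

\subsection{The smooth density}
We look for a solution squeezed between the barriers and the obstacle. We use a penalization in the spirit of \cite{Ber19}, adjusted ball by ball so that the density stays smooth.

\begin{prop}\label{prop:squeeze}
There are $f\in C^\infty(\PP^4)$, positive outside the origin of $X_0$, and a solution $\f$ of \eqref{MA}, such that $u_\ell\leq\f+\tau\leq g$ for all large $\ell$.
\end{prop}

\begin{proof}
Let $\mathcal C$ be the closure in $X$ of $\{|x|\geq c_0|\zeta|/5\}$, with the origin removed. It lies in $X_{\rm reg}$. By homogeneity and compactness, each ball $B(\xi,c\varrho(\xi))$ with $\xi\in\mathcal C$ carries coordinates in which $\om$ is uniformly comparable to the Euclidean metric.

Fix a small $\e_0>0$, to be chosen in Step 3. The constants $C,c$ below do not depend on it. Cover $\mathcal C$ by balls $B_i=B(\xi_i,r_i)$, where
$$
\xi_i\in\mathcal C,\qquad\varrho_i=\varrho(\xi_i),\qquad r_i=\e_0\varrho_i^{N+1},
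$$
in such a way that the balls $\frac15B_i$ are disjoint. Their dilates by any fixed factor have bounded overlap and accumulate only at the origin. Put $\La_i=\La(\xi_i)$. Choose smooth functions $0\leq\chi_i\leq1$ on $\PP^4$, equal to $1$ on $B_i$ and supported in the ball of radius $2r_i$, whose derivatives of order $j$ are $O(r_i^{-j})$.

By \eqref{eq:Theta}, the function $f_0=c_3\exp(-6|\xi|^{-2})$ satisfies $f_0<1$ and $(dd^c\Theta)^3\geq2f_0\om^3$ if $c_3>0$ is small. For a sequence $t=(t_i)$ in $[0,1]$, set
$$
f_t=f_0+2\sum_it_i\La_i^3\chi_i .
$$
Since $\La_i=O(\varrho_i^j)$ for all $j$, this function is smooth on $\PP^4$. It is at most $C$, and it is positive outside the origin.

Let $\f_g$ be the largest $\om$-psh function below $g-\tau$. For a smooth obstacle one has $\MA(\f_g)=\mathbf 1_{\{\f_g=g-\tau\}}(dd^cg)^3$, see \cite{Ber19,DT21}. Outside $\mathcal C$ the function $g$ depends only on $\zeta$. So $\MA(\f_g)$ is carried by $\mathcal C\cap\{\f_g=g-\tau\}$, and it is at most $\La_i^3\om^3$ on $B_i$.

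\smallskip
{\bf Step 1.} {\it Choice of $t$.}
The mass of $f_t\om^3$ is less than $\Vol(X)$ if all $t_i=0$. By the bound on $\MA(\f_g)$, it is at least $2\Vol(X)$ if all $t_i=1$. The set $\mathcal K$ of those $t$ for which it equals $\Vol(X)$ is thus nonempty. It is convex and compact in the Hilbert space of square summable sequences for the summable weights $w_i=\int_X\La_i^3\chi_i\om^3$.

For $t\in\mathcal K$ let $\f_t$ solve \eqref{MA} with density $f_t$ and $\sup\f_t=0$. By Theorem A, Ascoli's theorem and uniqueness, $t\mapsto\f_t$ is continuous for the uniform norm. Set
$$
m_i(t)=\max_{\overline{2B_i}}(\f_t+\tau-g).
$$
Compose $t\mapsto t+m(t)$ with the nearest point projection onto $\mathcal K$. Schauder's theorem provides a fixed point $t$, and it satisfies $\sum_iw_im_i(t)(t_i'-t_i)\leq0$ for all $t'\in\mathcal K$. Moving a little mass from the index $j$ to the index $i$, we see that $m_i\leq m_j$ whenever $t_i<1$ and $t_j>0$.

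We set $f=f_t$. Adding a constant to $\f_t$, we get a solution $\f$ for which $\Phi=\f+\tau$ satisfies
\begin{equation}\label{eq:VI}
\max_{\overline{2B_i}}(\Phi-g)\leq0\ \text{ if }t_i<1,\qquad\max_{\overline{2B_i}}(\Phi-g)\geq0\ \text{ if }t_i>0 .
\end{equation}

{\bf Step 2.} {\it The upper bound.}
If a point of $B_i$ satisfies $\f>\f_g=g-\tau$, then $t_i=1$, so $f\geq2\La_i^3$ at this point. Hence $2\MA(\f_g)\leq\MA(\f)$ on $\{\f_g<\f\}$. By the comparison principle, $\MA(\f_g)$ has no mass on this set. The domination principle gives $\f\leq\f_g$, and so $\Phi\leq g$.

\smallskip
{\bf Step 3.} {\it The lower bound.}
Write $u=u_\ell$. By Lemma \ref{lem:barrier}(i), $\Phi-u$ tends to $+\infty$ at infinity, and it does so at the origin too. Suppose that its minimum is negative, attained at $y\in X_0\setminus\{0\}$. Set
$$
E=\{f>f_0\}\cap\{\Phi<(u+g)/2\}.
$$

Assume first that $y\in\overline{2B_i}$ for some $i$. Let $\B=\{|z|<r\}$ be a coordinate ball centred at $y$, with $r=r_i$. By \eqref{eq:Theta} and Lemma \ref{lem:barrier}(i), there is $\lambda\geq c\exp(-C\varrho_i^{-2})$ such that
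\begin{equation}\label{eq:lambda}
\Theta-\lambda|z|^2\ \text{ is psh}\qquad\text{and}\qquad\lambda r^2\leq g-u\qquad\text{on }\B\cap X_0 .
\end{equation}

We show that $E$ fills a tiny part of $\B$. The set $E\cap\B$ is covered by a bounded number of balls $2B_j$ with $t_j>0$ and $\varrho_j$ comparable to $\varrho_i$. By \eqref{eq:VI} and Step 2, the function $\Phi-g\leq0$ vanishes at some $z_j\in\overline{2B_j}$. On a ball of radius $Cr_j$ about $z_j$, the function
$$
\big(\Phi-g+C\La_j|z-z_j|^2\big)\big/\big(C'\La_jr_j^2\big)
$$
is psh, less than $1$, and zero at the centre. For such a function $w$, the mean value of $e^{-w}$ on the ball of half radius is bounded by a dimensional constant \cite[Theorem 4.4.5]{Hor90}. On $E\cap2B_j$ we have $\Phi-g\leq-c\La_j\varrho_j^{2N}$, by Lemma \ref{lem:barrier}(ii). It follows that
$$
\Vol(E\cap\B)\leq Cr^6\exp(-c\,\e_0^{-2}\varrho_i^{-2}).
$$

Let $v$ be the continuous psh solution of $(dd^cv)^3=\mathbf 1_E(f-f_0)\om^3$ in $\B$ with zero boundary values. On the unit ball, such a solution is bounded by a constant times the cube root of the $L^2$ norm of the density \cite{CP92}. After scaling we obtain
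$$
|v|\leq Cr^2\exp(-c\,\e_0^{-2}\varrho_i^{-2})<\lambda r^2/2,
$$
provided $\e_0$ is small enough. This choice of $\e_0$ does not depend on $i$ or $\ell$.

If $y$ lies in no $\overline{2B_i}$, we put $z=\xi-y$ and take a small ball $\B=\{|z|<r\}$ in $X_0\setminus\{0\}$ on which $f=f_0$. We choose $\lambda>0$ satisfying \eqref{eq:lambda}, and we set $v=0$.

In both cases, consider on $\B\cap X_0$ the psh function
$$
\p=u+(\Phi-u)(y)+v+\lambda(r^2/2-|z|^2).
$$
The open set $O=\{\p>\Phi\}$ contains $y$ and is relatively compact in $\B\cap X_0$. On $O$ we have $\Phi<u+\lambda r^2/2\leq(u+g)/2$, so $O\cap\{f>f_0\}\subset E$. As $\p-\Theta-v$ is psh,
$$
(dd^c\p)^3\geq(dd^c\Theta)^3+(dd^cv)^3\geq(f+f_0)\,\om^3\quad\text{on }O.
$$
Extend $\max(\p,\Phi)-\tau$ to $X$ by $\f$. The comparison principle then gives $\int_O(f+f_0)\om^3\leq\int_Of\om^3$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem C]
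Let $\Phi=\f+\tau$ be as above. The disc $\zeta\mapsto A_\ell(F(\zeta),\zeta)$, $|\zeta|\leq1$, lies in the region where $\sigma$ is the logarithm of the modulus of the last coordinate and $\Gamma=L_\ell$. So $\Phi-L_\ell$ is subharmonic on it. On its boundary $\Sigma_\ell$ we have $\Phi\leq g=L_\ell-b_\ell$. At its centre $\xi_\ell=A_\ell(F(0),0)$ we infer
$$
\Phi(\xi_\ell)\leq L_\ell(\xi_\ell)-b_\ell .
$$
At the singular point $\xi_\ell'=A_\ell(0,0)$ we have $L_\ell(\xi_\ell')=L_\ell(\xi_\ell)$, and
$$
\Phi(\xi_\ell')\geq u_\ell(\xi_\ell')\geq L_\ell(\xi_\ell)-b_\ell+\tfrac12b_\ell e^{-4\ell}.
$$
These two points are at distance at most $e^{-\ell^2/1600}$, and $\tau$ is smooth. Hence $m_\f(e^{-\ell^2/1600})\geq\frac14b_\ell e^{-4\ell}$ for large $\ell$.

Given a small $\de$, take the least index with $e^{-\ell^2/1600}\leq\de$, so that $\ell\leq41\sqrt{|\log\de|}$. Conditions \eqref{eq:b} allow $\ell^{-1}|\log b_\ell|$ to tend to infinity as slowly as we wish. The theorem follows.
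\end{proof}

\begin{rem}
The same argument applies to $\f_g$, so envelopes of smooth functions on $X_3$ need not be H\"older continuous. Note also that $\f$ is a stationary solution of \eqref{eq:flow}, with $\om_t=\om$ and $F=0$. A Monge-Amp\`ere flow with smooth coefficients therefore need not produce H\"older continuity in positive time.
\end{rem}

\section{The optimal modulus on the cubic threefold}

In this section $f\in L^q$ with $q>1$. We use homogeneous coordinates $(x,Z)\in S\times\C^2$ and set
$$
\hat\f(x,Z)=\f([x:Z])+\log|(x,Z)| .
$$
This function is psh, and it is continuous outside the origin by Theorem A. Continuous psh functions with the same homogeneity correspond to $\om$-psh functions on $X$.

\subsection{A scale invariant estimate}

\begin{lem}\label{lem:logHolder}
There is $\alpha>0$ with the following property. If $\e$ is small, $1/2\leq|(x,Z)|\leq2$, $x\neq0$, $|x'-x|\leq c\e|x|$ and $|Z'-Z|\leq c\e$, then
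$$
\hat\f(x',Z')\leq\hat\f(x,Z)+C\e^\alpha+C\e\big|\log|x|\big| .
$$
\end{lem}

\begin{proof}
For $x=\Psi(z,v)$ and $y,t\in\C$, set $T_{y,t}x=\Psi(z+y,\,v+t-2\bar zy)$. By \eqref{eq:theta} this does not depend on the choice of $(z,v)$. It commutes with dilations, and $r(T_{y,t}x)=e^{\re t+|y|^2}r(x)$. Taking $z$ in a fundamental domain, we see that $(y,t)\mapsto T_{y,t}x/|x|$ is a bi-Lipschitz chart of $S$ near $(0,0)$, uniformly in $x$.

For $x\neq0$ define
$$
w(x,Z)=\sup\Big\{\hat\f\big(T_{y,t}x,\ Z+A(x,Z)\big)-|t|^2/\e\Big\},
$$
where $|y|\leq\e$, $t\in\C$, and $A:\C^5\to\C^2$ is linear of norm at most $\e$. The first term is at most $\hat\f(x,Z)+C+|t|$, so only the values $|t|\leq C\sqrt\e$ matter, and $w$ is continuous.

We may use $v'=t-2\bar zy$ as a parameter in place of $t$. For fixed $(y,v',A)$ the first term is psh, and so is $4\e\log r(x)-|v'+2\bar zy|^2/\e$. Hence $w+4\e\log r$ is psh, and
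$$
\p=\frac{w+4\e\log r}{1+4\e}-\log|(x,Z)|
$$
defines an $\om$-psh function on $X_{\rm reg}$. It satisfies $\p\leq\f^{C\sqrt\e}+C\sqrt\e$, so it extends to $X$. Lemmas \ref{lem:L1} and \ref{lem:stab} give $\p\leq\f+C\e^\alpha$. It remains to take $|t|\leq\e$ in the definition of $w$.
\end{proof}

\subsection{Approaching the singular line}
For $Z\neq0$ and $s\geq1$, set
$$
M_s(Z)=\max\{\hat\f(x,Z)\,;\ r(x)\leq e^{-s}|Z|\}.
$$
This function is continuous. It is psh, being the supremum of the functions $\hat\f(e^{-s}\lambda(Z)x,Z)$ over $r(x)\leq1$ and linear forms $\lambda$ of norm at most $1$. Let
$$
\Omega(s)=\sup\{M_s(Z)-\hat\f(x,Z)\,;\ Z\neq0,\ r(x)\leq e^{-s}|Z|\}.
$$

\begin{lem}\label{lem:decay}
One has $\Omega(s)\leq Ce^{-c\sqrt s}$.
\end{lem}

\begin{proof}
Fix $s\geq2$, a small $\e$, and $Z$ with $|Z|=1$. The function $v=M_{s-1}(Z)-\hat\f(\cdot,Z)$ is plurisuperharmonic and nonnegative on $\{r<e^{1-s}\}$. By the maximum principle on the lines of $S$, its minimum on $\{r=e^{-s}\}$ is $m=M_{s-1}(Z)-M_s(Z)$.

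After a dilation we are dealing with the fixed compact subset $\{r=1\}$ of the fixed connected manifold $\{0<r<e\}$. By compactness of normalized families of psh functions, the infimum of $v$ on any ball of fixed radius centred on $\{r=1\}$ is at most $Cm$. By the three circles theorem, its infimum on the concentric ball of radius $c\e$ is at most $Cm|\log\e|$. Lemma \ref{lem:logHolder} then gives
$$
v\leq Cm|\log\e|+\eta\quad\text{on }\{r=e^{-s}\},\qquad\text{where }\eta=C(\e^\alpha+\e s).
$$
With $\theta=c/|\log\e|$, we deduce that on this set
$$
M_s(Z)-\hat\f(\cdot,Z)=v-m\leq(1-\theta)v+\eta\leq(1-\theta)\Omega(s-1)+\eta .
$$

The psh function $M_s-(1-\theta)\Omega(s-1)-2\eta$ is thus less than $\hat\f$ on the boundary of the tube $\{r(x)<e^{-s}|Z|\}$. Taking its maximum with $\hat\f$ inside the tube yields an $\om$-psh function on $X$. This function is at most $\sup\f+1$, and it equals $\f$ outside a set of volume $O(e^{-s})$. By Lemma \ref{lem:stab},
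$$
\Omega(s)\leq(1-\theta)\Omega(s-1)+C(\e^\alpha+\e s+e^{-cs}).
$$
For a large $s_1$, take $\e=e^{-\sqrt{s_1}}$, so that $\theta=c/\sqrt{s_1}$. Iterating the inequality from $s_1$ down to $s_1/2$ gives $\Omega(s_1)\leq Ce^{-c\sqrt{s_1}}$.
\end{proof}

\begin{proof}[Proof of Theorem D]
Two points at a small distance $\de$ have representatives $(x,Z)$ and $(x',Z')$ of norm $1$ which differ by $O(\de)$. If $|x|\geq\sqrt\de$, we apply Lemma \ref{lem:logHolder} with $\e=C\sqrt\de$.

Otherwise, choose $x''\in S$ with $|x''|=\sqrt\de$. Then
$$
|\hat\f(x,Z)-\hat\f(x'',Z)|+|\hat\f(x',Z')-\hat\f(x'',Z')|\leq2\,\Omega\big(\tfrac12|\log\de|-C\big),
$$
while Lemma \ref{lem:logHolder} bounds $\hat\f(x'',Z')-\hat\f(x'',Z)$ by a power of $\de$. We conclude by Lemma \ref{lem:decay}, and by exchanging the two points.
\end{proof}

\end{document}
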